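\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{The Correct Exponent for Approximating Parity and\\ Modular Counting by Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\textrm{Pr}}
\newcommand{\sgn}{\textrm{sgn}}
\newcommand{\rank}{\textrm{rank}}
\newcommand{\wt}{\textrm{wt}}
\newcommand{\AC}{\mathrm{AC}^0}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newtheorem*{defn}{Definition}
\newtheorem*{rmk}{Remark}

\begin{document}
\maketitle

\section{Introduction}

Let $A$ be a uniformly random point of $\{0,1\}^n$ and let $|A|$ be its Hamming weight. Many lower bounds in circuit complexity come down to asking how well a polynomial $P$ of degree $d$ can predict the parity of $|A|$, or more generally its residue modulo $q$. If the prediction is the \emph{sign} of a real polynomial, the best advantage for parity is of order $d/\sqrt n$. This follows from the asymptotic Gotsman-Linial Conjecture \cite{GL}, which was proved up to polylogarithmic factors for fixed $d$ by Kane \cite{Kane}, and recently in full in \cite{OpenAI}. If the prediction is the \emph{value} of a polynomial, the advantage has long been expected to be far smaller. Over finite fields the expectation is the following (see \cite{CGT,AB,Viola}).

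\begin{conj}\label{mainConj}
Fix a prime $p$, an integer $q\geq 2$ not divisible by $p$, and a complex number $\omega\neq 1$ with $\omega^q=1$. If $P$ is a polynomial over $\F_p$ of degree $(\log n)^{O(1)}$, then
$$
\left|\E\left[e^{2\pi i P(A)/p}\,\omega^{|A|}\right]\right| \leq \exp\left(-n^{\Omega(1)}\right).
$$
\end{conj}

To our knowledge, even a bound of $1/n$ was not known for degree $\log_2 n$. We prove Conjecture \ref{mainConj} with the correct exponent, which is $n/d^2$. It follows from an inequality that holds over any field and makes no assumption on the values that $P$ takes.

\begin{thm}\label{mainThm}
Let $q\geq 2$ and $d\geq 1$, and let $\F$ be a field containing a primitive $q$-th root of unity $\zeta$. Every polynomial $P$ over $\F$ of degree at most $d$ in $n$ variables satisfies
$$
\pr\left(P(A)=\zeta^{|A|}\right) \leq \frac1q + 3\exp\left(-\frac{n}{256\,q^{11}d^2}\right).
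$$
\end{thm}

\begin{cor}\label{sumCor}
Let $m$ be a prime power coprime to $q$, and let $\omega\neq1$ be a complex $q$-th root of unity. There are $C,c>0$, depending only on $m$ and $q$, so that every integer polynomial $P$ of degree at most $d$ satisfies
$$
\left|\E\left[e^{2\pi i P(A)/m}\,\omega^{|A|}\right]\right| \leq C\exp(-cn/d^2).
$$
\end{cor}

Symmetric polynomials show that the exponent $n/d^2$ cannot be improved (see Section \ref{sumSec}).

The bound passes to circuits with an exponent that is still nearly linear in $n$. An $\AC[p]$ circuit has AND, OR and $\MOD_p$ gates of unbounded fan-in, with negations free. Its size is its number of gates. The function $\MOD_p$ is $1$ when the number of true inputs is not divisible by $p$, and $0$ otherwise.

\begin{cor}\label{circuitCor}
Let $p$ be a prime not dividing $q\geq 2$. There are $C,c>0$, depending only on $p$ and $q$, so that the following holds for all $s\geq2$ and $\Delta\geq1$, with
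$$
\epsilon = C\exp\left(-\frac{cn}{(C\log s)^{2\Delta-2}}\right).
$$
\begin{enumerate}
\item If $f$ is computed by an $\AC[p]$ circuit of size $s$ and depth $\Delta$, then for every residue $u$,
$$
\left|\pr\big(f(A)=1 \textrm{ and } |A|\equiv u \bmod q\big)-\tfrac1q\pr\big(f(A)=1\big)\right|\leq \epsilon.
$$
\item If $\MOD_q$ is a threshold function, with integer weights $w_i$, of any number of such circuits, then $\sum_i|w_i|\geq 1/\epsilon$.
\end{enumerate}
\end{cor}

For example, a majority of constant depth, polynomial size $\AC[3]$ circuits needs fan-in $2^{n/(\log n)^{O(1)}}$ to compute parity.

Over the reals, Razborov and Viola \cite{RV} found that polynomials of very small degree have no advantage at all in computing parity. This was known up to degree about $\frac12\log_2 n$. We show that it persists up to degree of order $\sqrt n$.

\begin{thm}\label{realThm}
Let $P$ be a polynomial of degree at most $d$ over a field of characteristic zero, where $1\leq d<\sqrt n/6$. Then
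$$
\pr\left(P(A)=(-1)^{|A|}\right)\leq \frac12,
$$
with equality if and only if $P$ takes only the values $\pm1$ on $\{0,1\}^n$.
\end{thm}

The range of $d$ is optimal up to a constant factor, since interpolating parity on the middle $O(\sqrt n)$ layers of the cube gives agreement $0.99$.

\subsection{Previous Work}

The dimension argument of Smolensky \cite{Smo87,Smo93} shows that over a field of characteristic other than $2$, a degree-$d$ polynomial agrees with parity with probability at most $1/2+O(d/\sqrt n)$. Together with the approximations of Razborov \cite{Raz}, it gives the classical lower bounds for $\AC[p]$. Exponentially small correlation was proved for symmetric polynomials in \cite{CGT} and for quadratic polynomials modulo $3$ in \cite{Green}. For general polynomials, Bourgain \cite{Bourgain} obtained a bound of the form $\exp(-n/2^{O(d)})$ (see also \cite{GRS,VW}). His bound allows composite $m$, but it is trivial once $d$ reaches $\log_2 n$.

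The closest earlier result is that of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV}, who passed the logarithmic degree barrier with a different hard function. They show that the XOR of $k$ majorities on disjoint blocks of $\ell$ bits has correlation at most $(4d/\sqrt\ell)^k$ with every Boolean-valued polynomial of degree $d$ over any field. We owe to their theorem the idea that Smolensky's error term should multiply across blocks. We do not use the theorem itself, and our proofs are self-contained, though they may well overlap with theirs in method.

For circuits without modular gates, the analogue of the first part of Corollary \ref{circuitCor} for parity is due to H{\aa}stad \cite{Hastad} and to Impagliazzo, Matthews and Paturi \cite{IMP}. Thresholds of such circuits were treated in \cite{ABFR}.

The inequality in Theorem \ref{realThm} was proved for $d\leq\frac12\log_2\log_2 n$ in \cite{RV}. Meka, Nguyen and Vu \cite{MNV} used Kane's sensitivity bound \cite{Kane} to reach $d\leq \log n/(15\log\log n)$. The optimal polynomial Littlewood-Offord inequality presented by Grebennikov \cite{Greb} reaches $d\leq c\log_2 n$ for any $c<1/2$. All three proofs use anticoncentration estimates whose dependence on $d$ is necessarily exponential, and ours avoids such estimates. It does borrow from \cite{Greb} the device of controlling a compressed multiplication operator by its rank and its norm.

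\subsection{Overview of our Technique}

Write $Y$ for the function $\zeta^{|x|}$. The number of points at which $P\neq Y$ is the rank of multiplication by $Y-P$. We bound this rank from below by finding a notion of degree that is raised more by $Y$ than by $P$. With the ordinary degree this is Smolensky's argument, and it loses the monomials near the middle level.

To do better, we split the coordinates into blocks and attach an auxiliary nilpotent operator to each block. When $q=2$ these operators anticommute, as in a Koszul complex. After a change of basis, the leading term of $Y-P$ on a given monomial is a linear combination of the operators of those blocks in which the monomial is far from balanced. Every non-zero combination has large rank, so a single unbalanced block is enough. We lose only the monomials that are nearly balanced in every block, and these are exponentially rare.

Section \ref{backSec} collects notation and three elementary lemmas. Section \ref{overviewSec} recasts Smolensky's bound in our language and builds the change of basis. Section \ref{mainSec} proves Theorem \ref{mainThm}, Section \ref{corSec} deduces the Corollaries, and Section \ref{realSec} proves Theorem \ref{realThm}.

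\section{Background and Notation}\label{backSec}

\subsection{Notation}

Until Section \ref{corSec} we fix $q$, $d$, $\F$ and $\zeta$ as in Theorem \ref{mainThm}. The existence of $\zeta$ implies that $q\neq0$ in $\F$. We use the same letter for a function and for the operator of multiplication by it, and we write $[S,T]=ST-TS$.

Most of our work takes place on $\Z_q^N$, where $\Z_q=\Z/q\Z$. The characters
$$
e_a(z)=\zeta^{a_1z_1+\cdots+a_Nz_N},\qquad a\in\Z_q^N,
$$
form a basis of the space $\mathcal F$ of functions from $\Z_q^N$ to $\F$, and they satisfy $e_ae_c=e_{a+c}$. We let $\one=(1,\ldots,1)$ and $Y=e_{\one}$.

\begin{defn}
A function in $\mathcal F$ has \emph{degree at most $d$} if it is a sum of functions that each depend on at most $d$ coordinates. Equivalently, it is a linear combination of characters $e_c$ for which $c$ has at most $d$ non-zero entries.
\end{defn}

\subsection{Weights and Rank}

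\begin{defn}
Consider a finite dimensional vector space with a basis whose elements have been assigned integer weights. An operator has \emph{order at most $W$} if it sends each basis vector of weight $w$ into the span of the basis vectors of weight at most $w+W$. Its \emph{part of order $W$} is obtained by keeping only those matrix entries that raise the weight by exactly $W$.
\end{defn}

Bounds on the order add under composition, and they may be negative.

\begin{lem}\label{rankLem}
If $T$ has order at most $W$, and $T_0$ is its part of order $W$, then $\rank(T)\geq\rank(T_0)$.
\end{lem}
\begin{proof}
Let $t$ be an indeterminate. In the matrix of $T$, multiply each column of weight $w$ by $t^{w+W}$ and each row of weight $w'$ by $t^{-w'}$. This preserves the rank over $\F(t)$. The new matrix has entries in $\F[t]$ and equals $T_0$ at $t=0$. A minor that is non-zero at $t=0$ is a non-zero polynomial.
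\end{proof}

\subsection{Operators that Commute up to a Root of Unity}

Let $\Lambda$ be the $q^k$-dimensional space over $\F$ with basis $v_j$, for $j\in\{0,\ldots,q-1\}^k$. For $1\leq b\leq k$, write $j^{+b}$ for the vector obtained from $j$ by adding $1$ to its $b$-th entry. Define
$$
\gamma_b v_j=\begin{cases}\zeta^{j_1+\cdots+j_{b-1}}\,v_{j^{+b}} & \textrm{if } j_b<q-1,\\ 0&\textrm{if } j_b=q-1.\end{cases}
$$
Then $\gamma_b^q=0$, and $\gamma_{b'}\gamma_b=\zeta\gamma_b\gamma_{b'}$ whenever $b<b'$. For $q=2$ this is the exterior algebra acting on itself. The version for general $q$ is also standard (see for instance \cite{Kap}).

\begin{lem}\label{gammaLem}
Let $\gamma=\sum_b\phi_b\gamma_b$ with $\phi_b\in\F$. Then $\gamma^q=0$. If some $\phi_b$ is non-zero, then $\rank(\gamma)\geq(1-1/q)q^k$.
\end{lem}
\begin{proof}
If $TS=\zeta ST$, then for $0<u<q$ the coefficient of $S^uT^{q-u}$ in $(S+T)^q$ is the Gaussian binomial coefficient
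$$
\prod_{i=1}^u\frac{1-\zeta^{q-i+1}}{1-\zeta^i}=0.
$$
Hence $(S+T)^q=S^q+T^q$. Adding the terms of $\gamma$ one at a time gives $\gamma^q=\sum_b\phi_b^q\gamma_b^q=0$.

Now suppose that $\phi_b\neq0$, and give $v_j$ the weight $j_b$. Then $\gamma$ has order at most $1$, and its part of order $1$ is $\phi_b\gamma_b$, which has rank $(q-1)q^{k-1}$. The claim follows from Lemma \ref{rankLem}.
\end{proof}

\subsection{Pluralities and Margins}

\begin{defn}
Given a string $a\in\Z_q^\ell$, count the occurrences of each of the $q$ symbols. The \emph{margin} $r(a)$ is the largest count minus the second largest. If $r(a)>0$ we let $\phi(a)=\zeta^{-u}$, where $u$ is the most common symbol. If $r(a)=0$ we let $\phi(a)=0$.
\end{defn}

\begin{lem}\label{marginLem}
The following hold.
\begin{enumerate}
\item $r(a+\one)=r(a)$ and $\phi(a+\one)=\zeta^{-1}\phi(a)$.
\item If $a$ and $a'$ differ in at most $h$ places, then $|r(a)-r(a')|\leq2h$. If in addition $\phi(a)\neq\phi(a')$, then $r(a')\leq 2h$.
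\item If $a$ is uniformly random and $R$ is a positive integer, then $\pr(r(a)<R)\leq q^{5/2}R/\sqrt\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
Adding $\one$ shifts the symbols cyclically, which gives the first claim. Changing $h$ entries moves each count by at most $h$, so it moves each of the two largest counts by at most $h$. If $r(a')>2h$, the most common symbol of $a'$ is therefore also the unique most common symbol of $a$. This gives the second claim.

For the third, fix two symbols, and let $M$ be the number of entries equal to one of them. Given $M$, the difference of the two counts is a sum of $M$ independent signs. It thus takes any one value with probability at most $1/\sqrt{M+1}$. Since $M$ is binomial with parameters $\ell$ and $2/q$,
$$
\E\left[\frac1{\sqrt{M+1}}\right]\leq\E\left[\frac1{M+1}\right]^{1/2}\leq\sqrt{\frac q{2\ell}}.
$$
Take a union bound over the at most $q^2/2$ pairs of symbols and the at most $2R$ differences of absolute value less than $R$.
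\end{proof}

\section{Overview of our Technique}\label{overviewSec}

\subsection{Proof of a Simpler Bound}

As motivation, we derive Smolensky's bound for $q=2$ from Lemma \ref{rankLem}. Here $a\in\{0,1\}^N$, and $Y$ sends $e_a$ to the character indexed by the complement of $a$. Let the weight of $e_a$ be $2|a|-N$, truncated to the interval $[-d-1,d+1]$. A function $P$ of degree at most $d$ has order at most $2d$. The operator $Y$ negates weights, so it has order at most $2d+2$. It raises the weight by exactly this much when $2|a|-N\leq-d-1$. The part of $Y-P$ of order $2d+2$ therefore does not involve $P$, and
$$
\pr(P\neq Y)=2^{-N}\rank(Y-P)\geq\pr_a\big(2|a|-N\leq-d-1\big)=\frac12-O(d/\sqrt N).
$$

Now split the coordinates into $k$ blocks, each of size a large multiple of $d^2$. All but a $2^{-k}$ fraction of the indices $a$ are far from balanced in at least one block, and we would like to run the argument in that block. Adding together the weights of the blocks does not achieve this, since the imbalances have different signs and cancel. We will instead use these signs as the coefficients of the operators $\gamma_b$, where by Lemma \ref{gammaLem} they cannot cancel. The weights will then depend only on the sizes of the imbalances.

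\subsection{The Operator $\delta$}\label{deltaSec}

We return to general $q$. Fix $k$ disjoint blocks of $\ell$ coordinates each, where $k\ell\leq N$. For $a\in\Z_q^N$, let $r_b(a)$ and $\phi_b(a)$ be the values of $r$ and $\phi$ on the restriction of $a$ to block $b$. We work in $\mathcal F\otimes\Lambda$, on which functions act by multiplying the first factor.

\begin{defn}
The operator $\delta$ on $\mathcal F\otimes\Lambda$ is given by
$$
\delta(e_a\otimes v)=e_a\otimes\sum_{b=1}^k\phi_b(a)\gamma_bv.
$$
\end{defn}

We can make $\delta$ appear next to $Y$ by a change of basis.

\begin{lem}\label{conjLem}
We have $\delta^q=0$. Moreover, there is an invertible operator $U$ so that $U$ and $U^{-1}$ are both polynomials in $\delta$, and
$$
U^{-1}YU=(1+\delta)Y.
$$
\end{lem}
\begin{proof}
The first statement is Lemma \ref{gammaLem}, applied on each subspace $e_a\otimes\Lambda$. Since $Ye_a=e_{a+\one}$, the first part of Lemma \ref{marginLem} gives $\delta Y=\zeta^{-1}Y\delta$. That is, $Y\delta=\zeta\delta Y$.

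Let $G(t)=\sum_{i=0}^{q-1}g_it^i$, where $g_0=1$ and $g_i=g_{i-1}/(\zeta^i-1)$ for $1\leq i<q$. Comparing coefficients shows that
$$
G(\zeta t)\equiv(1+t)G(t)\pmod{t^q}.
$$
Put $U=G(\delta)$. Since $g_0=1$ and $\delta$ is nilpotent, $U$ has an inverse that is a polynomial in $\delta$. Finally,
$$
YU=G(\zeta\delta)Y=U(1+\delta)Y.\qedhere
$$
\end{proof}

\section{Proof of the Main Theorem}\label{mainSec}

We first prove the analogue of Theorem \ref{mainThm} for inputs that are uniform in $\Z_q^N$. We then pass to the hypercube by a random restriction.

\subsection{The Uniform Case}

\begin{prop}\label{uniformProp}
Let $P\in\mathcal F$ have degree at most $d$, let $Z$ be uniform in $\Z_q^N$, and let $\ell=64q^9d^2$. Then
$$
\pr(P(Z)=Y(Z))\leq\frac1q+2^{-\lfloor N/\ell\rfloor}.
$$
\end{prop}
\begin{proof}
Let $k=\lfloor N/\ell\rfloor$, which we may assume is positive. Take $\delta$ and $U$ from Section \ref{deltaSec}, and let
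$$
T=U^{-1}(Y-P)U.
$$
On $\mathcal F$, the operator $Y-P$ is diagonal in the basis of point indicators. Therefore
\begin{equation}\label{rankEqn}
\rank(T)=q^{N+k}\,\pr(P(Z)\neq Y(Z)).
\end{equation}
On the other hand, Lemma \ref{conjLem} gives
\begin{equation}\label{expandEqn}
T=\delta Y+Y-P-U^{-1}[P,U].
\end{equation}
We will choose weights for which the first term dominates. Let
$$
W=2qd,\qquad R=2qW=4q^2d,\qquad w_b(a)=W-R+\min(r_b(a),R),
$$
and set
$$
\wt(e_a\otimes v_j)=\sum_{b=1}^kj_b\,w_b(a).
$$
Thus $w_b(a)\leq W$, with equality exactly when $r_b(a)\geq R$, while $w_b(a)$ is very negative when block $b$ is close to a tie. We now bound the order of each operator in Equation \eqref{expandEqn}.

\medskip
\emph{The operator $Y$.} Since $r_b(a+\one)=r_b(a)$, the operator $Y$ permutes the basis and preserves weights.

\medskip
\emph{The operator $\delta$.} Passing from $e_a\otimes v_j$ to $e_a\otimes v_{j^{+b}}$ raises the weight by $w_b(a)$. Hence $\delta$ has order at most $W$, and its part of order $W$ is
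$$
\delta_0(e_a\otimes v)=e_a\otimes\sum_{b\,:\,r_b(a)\geq R}\phi_b(a)\gamma_bv.
$$

\medskip
\emph{The operator $P$.} Write $P=\sum_cP_ce_c$, where each $c$ has at most $d$ non-zero entries. Since the blocks are disjoint, Lemma \ref{marginLem} gives $\sum_b|w_b(a+c)-w_b(a)|\leq2d$ for each such $c$. As $0\leq j_b\leq q-1$, it follows that
\begin{equation}\label{lipEqn}
\wt(e_{a+c}\otimes v_j)-\wt(e_a\otimes v_j)\leq2d(q-1)=W-2d.
\end{equation}
So $P$ has order at most $W-2d$. Note that this bound does not depend on the number of blocks.

\medskip
\emph{The commutator $[P,\delta]$.} From the definitions,
$$
[P,\delta](e_a\otimes v_j)=\sum_c\sum_bP_c\,\big(\phi_b(a)-\phi_b(a+c)\big)\;e_{a+c}\otimes\gamma_bv_j.
$$
In any non-zero term, Lemma \ref{marginLem} shows that $r_b(a+c)\leq2d$, and so $w_b(a+c)\leq W-R+2d$. Together with Equation \eqref{lipEqn}, this shows that $[P,\delta]$ has order at most
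$$
(W-2d)+(W-R+2d)=-(2q-2)W.
$$

\medskip
\emph{The operator $U^{-1}[P,U]$.} We have $[P,\delta^i]=\sum_{u+u'=i-1}\delta^u[P,\delta]\delta^{u'}$. Since $U$ and $U^{-1}$ are polynomials in $\delta$, and $\delta^q=0$, the operator $U^{-1}[P,U]$ is a linear combination of terms $\delta^u[P,\delta]\delta^{u'}$ with $0\leq u,u'\leq q-1$. Each of these has order at most $(2q-2)W-(2q-2)W=0$.

\medskip
The last three terms of Equation \eqref{expandEqn} thus have order strictly less than $W$. So $T$ has order at most $W$, and its part of order $W$ is $\delta_0Y$. By Lemma \ref{rankLem} and the invertibility of $Y$,
$$
\rank(T)\geq\rank(\delta_0).
$$

The operator $\delta_0$ preserves each subspace $e_a\otimes\Lambda$. If $r_b(a)\geq R$ for some $b$, then $\phi_b(a)\neq0$, and by Lemma \ref{gammaLem} the rank of $\delta_0$ on this subspace is at least $(1-1/q)q^k$. For uniformly random $a$ the margins $r_b(a)$ are independent, and by Lemma \ref{marginLem},
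$$
\pr(r_b(a)<R)\leq\frac{4q^{9/2}d}{\sqrt\ell}=\frac12.
$$
Hence $\rank(\delta_0)\geq(1-2^{-k})(1-1/q)q^{N+k}$. Comparing with Equation \eqref{rankEqn}, we obtain
$$
\pr(P(Z)\neq Y(Z))\geq(1-2^{-k})\left(1-\frac1q\right)\geq1-\frac1q-2^{-k}.\qedhere
$$
\end{proof}

\subsection{Reducing to the Uniform Case}

For $q=2$, Proposition \ref{uniformProp} is already a statement about the hypercube. For larger $q$, we extract uniform residues from groups of bits.

\begin{lem}\label{groupLem}
If $B$ is uniform in $\{0,1\}^{q^2}$, then $\pr(|B|\equiv u\bmod q)\geq1/(2q)$ for every $u$.
\end{lem}
\begin{proof}
We use Fourier inversion on $\Z_q$ and the bound $\cos\theta\leq e^{-\theta^2/2}$ for $0\leq\theta\leq\pi/2$. The probability differs from $1/q$ by at most
$$
\frac1q\sum_{i=1}^{q-1}|\cos(\pi i/q)|^{q^2}\leq\frac2q\sum_{i\geq1}e^{-\pi^2i^2/2}<\frac1{2q}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
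Let $\mu$ be the distribution on $\{0,1\}^{q^2}$ obtained by choosing a uniform residue modulo $q$, and then a uniform string whose Hamming weight has that residue. By Lemma \ref{groupLem}, $\mu$ is pointwise at most twice the uniform distribution. The uniform distribution therefore equals $(\mu+\nu)/2$ for some distribution $\nu$.

We sample $A$ as follows. Form $K=\lfloor n/q^2\rfloor$ groups of $q^2$ coordinates, and assign any leftover coordinates uniformly. Declare each group \emph{active} independently with probability $1/2$, and sample the inactive groups from $\nu$. Let $N$ be the number of active groups. For the $i$-th active group and each $u\in\Z_q$, choose a uniform string $\psi_i(u)$ of weight congruent to $u$. Finally, choose $Z\in\Z_q^N$ uniformly, and give the $i$-th active group the value $\psi_i(Z_i)$.

Condition on everything except $Z$. Each coordinate of $A$ now depends on at most one $Z_i$, so $P(A)$ is a function of $Z$ of degree at most $d$. Moreover, $\zeta^{|A|}=\zeta^{u_0}Y(Z)$ for a constant $u_0$. We apply Proposition \ref{uniformProp} to $\zeta^{-u_0}P(A)$ and average. Using $2^{-1/\ell}\leq1-1/(2\ell)$, we find that
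\begin{align*}
\pr\left(P(A)=\zeta^{|A|}\right)-\frac1q&\leq2\,\E\left[2^{-N/\ell}\right]=2\left(\frac{1+2^{-1/\ell}}2\right)^K\\
&\leq2\exp\left(-\frac K{4\ell}\right)\leq3\exp\left(-\frac n{4q^2\ell}\right).
\end{align*}
Since $4q^2\ell=256q^{11}d^2$, this is the stated bound.
\end{proof}

\section{Proofs of the Corollaries}\label{corSec}

In this Section, implied constants may depend on $q$ and on $m$ or $p$.

\subsection{Exponential Sums}\label{sumSec}

\begin{lem}\label{boolLem}
Let $g:\{0,1\}^n\rightarrow\{0,1\}$ be given by a polynomial of degree at most $d$ over a field whose characteristic does not divide $q$. Regard $g$ as real valued. Then for every complex $q$-th root of unity $\omega\neq1$,
$$
\left|\E\left[g(A)\omega^{|A|}\right]\right|\leq6q\exp\left(-\frac n{256\,q^{11}d^2}\right).
$$
\end{lem}
\begin{proof}
Extend the field so that it contains a primitive $q$-th root of unity $\zeta$. Let $\eta$ be the error term in Theorem \ref{mainThm}, and let $\pi_u=\pr(g(A)=1\textrm{ and }|A|\equiv u \bmod q)$. Applying the Theorem to $\zeta^ug+\zeta^{u'}(1-g)$ gives
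$$
\pi_u+\pr(|A|\equiv u' \bmod q)-\pi_{u'}\leq\frac1q+\eta.
$$
Averaging over $u'$, we get $\pi_u-\E[g]/q\leq\eta$ for every $u$. These $q$ differences sum to zero, so their absolute values sum to at most $2q\eta$. The Lemma follows because
$$
\E\left[g(A)\omega^{|A|}\right]=\sum_u\omega^u\big(\pi_u-\E[g]/q\big).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{sumCor}]
Let $m$ be a power of the prime $p$. By Lucas' Theorem, the functions $t\mapsto\binom ti\bmod p$ for $0\leq i<m$ have period $m$. Their values on $\{0,\ldots,m-1\}$ form a unitriangular matrix, so they span all $\F_p$-valued functions of period $m$.

Reducing the coefficients modulo $m$, we may write $P$ as a sum of monomials with coefficient $1$, allowing repetitions. On $\{0,1\}^n$, the function $\binom{P(x)}i$ is then the $i$-th elementary symmetric polynomial in these monomials, which has degree at most $id$. Hence for each $t$, the indicator $g_t$ of the event $P(x)\equiv t\bmod m$ has degree at most $(m-1)d$ over $\F_p$. Now write $e^{2\pi iP/m}=\sum_{t=0}^{m-1}e^{2\pi it/m}g_t$ and apply Lemma \ref{boolLem} to each term.
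\end{proof}

\begin{rmk}
The exponent is optimal. Take $m=p\leq d$ and $\omega=e^{2\pi i/q}$. Let $Q$ be the largest power of $p$ not exceeding $d$, and choose $j$ with $|1/q-j/Q|\leq1/(2Q)$. Then
$$
\left|\E\left[e^{-2\pi ij|A|/Q}\omega^{|A|}\right]\right|\geq\cos(\pi/(2Q))^n=\exp(-O(n/d^2)).
$$
So the indicator $g$ of some residue class of $|x|$ modulo $Q$ has $|\E[g(A)\omega^{|A|}]|\geq\exp(-O(n/d^2))/d$. As above, $g$ has degree less than $Q$ over $\F_p$. Since $e^{2\pi ig/p}=1+(e^{2\pi i/p}-1)g$, one of $P=0$ and $P=g$ attains the same lower bound in Corollary \ref{sumCor}, up to a constant factor.
\end{rmk}

\subsection{Circuits and Thresholds of Circuits}

Replacing a circuit by a single polynomial with exponentially small error would cost too much in the degree. We instead use Razborov's approximation \cite{Raz} with constant error, together with the fact that its correctness is certified by equations of low degree. Certificates of this kind appear in \cite{KS}.

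\begin{defn}
A \emph{$D$-variety} is the common zero set in $\{0,1\}^n$ of any number of polynomials over $\F_p$ of degree at most $D$.
\end{defn}

Intersections of $D$-varieties are $D$-varieties. The indicator of the $D$-variety $V$ defined by $P_1,P_2,\ldots$ is the average of $e^{2\pi iP/p}$ over all $P$ in the $\F_p$-span of the $P_i$. Corollary \ref{sumCor} therefore gives, for every complex $q$-th root of unity $\omega\neq1$,
\begin{equation}\label{varietyEqn}
\left|\E\left[1_V(A)\,\omega^{|A|}\right]\right|\leq C\exp(-cn/D^2).
\end{equation}

\begin{proof}[Proof of Corollary \ref{circuitCor}]
Using negations, we may assume that every gate is an OR or a $\MOD_p$, and that every gate leads to the output. Let $S$ be the set of inputs on which the output gate is $0$. Then $f$ is either $1_S$ or $1-1_S$.

Let $L=\lceil\log_p(2s)\rceil$. Working up from the inputs, we assign to each gate $v$ other than the output a random $\{0,1\}$-valued polynomial $P_v$ over $\F_p$. Write $P_u$ for the polynomials on the wires entering $v$. Each of these is a variable, a constant, the polynomial of an earlier gate, or one minus such a polynomial. If $v$ is a $\MOD_p$ gate, let $P_v=(\sum_uP_u)^{p-1}$. If $v$ is an OR gate, let
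$$
P_v=1-\prod_{i=1}^L\left(1-\Big(\sum_u\lambda_{i,u}P_u\Big)^{p-1}\right),
$$
with fresh independent uniform coefficients $\lambda_{i,u}\in\F_p$. All of these polynomials have degree at most $D=((p-1)L)^{\Delta-1}$.

Let $V$ be the $2D$-variety defined by the equations $(1-P_v)P_u=0$, for every OR gate $v$ other than the output and every wire $u$ entering it. At an OR gate, $P_v=1$ always implies that some $P_u=1$, and on $V$ the converse holds as well. By induction, at each point of $V$ every $P_v$ equals the value of its gate. For a fixed point, the equations at a given gate fail with probability at most $p^{-L}\leq1/(2s)$. Thus each point lies in $V$ with probability at least $1/2$.

The set $V\cap S$ is also a $2D$-variety. If the output gate is an OR, we add the equations $P_u=0$ for the wires entering it. If it is a $\MOD_p$ gate, we add the equation $\sum_uP_u=0$.

Take $t$ independent copies $V_1,\ldots,V_t$ of $V$, and fix an outcome in which they cover all but a $2^{-t}$ fraction of the cube. Then $S$ differs from $\bigcup_i(V_i\cap S)$ on a set of measure at most $2^{-t}$. By inclusion-exclusion, the indicator of this union is a signed sum of fewer than $2^t$ indicators of $2D$-varieties. Equation \eqref{varietyEqn} now gives
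$$
\left|\E\left[1_S(A)\,\omega^{|A|}\right]\right|\leq2^{-t}+2^tC\exp\left(-\frac{cn}{4D^2}\right).
$$
With $t=\lfloor cn/(8D^2)\rfloor$, the right hand side is at most some $\epsilon'=O(\exp(-\Omega(n/D^2)))$. The same bound holds for the constant function $1$, by Equation \eqref{varietyEqn}. Since $D\leq O(\log s)^{\Delta-1}$, Fourier inversion on $\Z_q$ proves the first claim.

For the second claim, suppose that the integer valued function $H=\sum_iw_if_i$ lies on one side of a threshold when $|x|\equiv0 \bmod q$, and on the other side otherwise. Then
$$
\big|\,\E[H(A)\mid|A|\equiv0]-\E[H(A)\mid|A|\equiv1]\,\big|\geq1.
$$
Since $\sum_i|w_i|\geq1$, we may assume that $\epsilon'$ is less than a small constant. By the first claim, each residue then has probability $1/q+O(\epsilon')$, and $\E[f_i(A)\mid|A|\equiv u]=\E[f_i(A)]+O(\epsilon')$ for all $i$ and $u$. Hence $O(\epsilon')\sum_i|w_i|\geq1$, as required.
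\end{proof}

\section{Characteristic Zero}\label{realSec}

In characteristic zero, a low degree polynomial with values $\pm1$ is exactly orthogonal to parity. To handle a general polynomial, we prove a version of Smolensky's bound in which the error $d/\sqrt n$ is multiplied by the probability that $P$ takes some other value.

\begin{proof}[Proof of Theorem \ref{realThm}]
The field generated by the coefficients of $P$ embeds in $\C$, so we may assume that they are complex. Let $\chi(x)=(-1)^{|x|}$, and let $X$ be the set of points at which $P\notin\{1,-1\}$. Put
$$
\alpha=\pr(P=\chi),\qquad\beta=\pr(P=-\chi),\qquad\xi=|X|/2^n=1-\alpha-\beta.
$$
Recall that $\chi$ is orthogonal to every polynomial of degree less than $n$. If $X$ is empty, this gives $\alpha=\beta=1/2$. It remains to show that $\alpha<1/2$ when $\xi>0$.

Let $\kappa=\lceil n/2\rceil-d-1$, so that $2\kappa+2d<n$. Let $\mathcal V$ be the space of complex functions on the cube of degree at most $\kappa$, and let $\Pi$ be the orthogonal projection onto it. At most $2d+1$ levels lie strictly between $\kappa$ and $n-\kappa$, and each has measure at most $1/\sqrt n$. Hence
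\begin{equation}\label{dimEqn}
\dim\mathcal V=(1-\theta)2^{n-1},\qquad\textrm{where }\theta\leq\frac{3d}{\sqrt n}<\frac12.
\end{equation}

We first bound the dimension of the space $\mathcal V|_X$ of restrictions to $X$. The polynomial $P^2-1$ is non-zero exactly on $X$. So the bilinear form
$$
(f,g)\longmapsto\sum_{x\in X}\chi(x)\big(P(x)^2-1\big)f(x)g(x)
$$
on $\C^X$ is non-degenerate. For $f,g\in\mathcal V$, the sum may be extended to the whole cube, and it then vanishes because $(P^2-1)fg$ has degree less than $n$. Thus $\mathcal V|_X$ is contained in its own orthogonal complement under this form, and
\begin{equation}\label{isoEqn}
\dim\mathcal V|_X\leq|X|/2=\xi\,2^{n-1}.
\end{equation}

Let $h$ be the function that equals $-1$ where $P=-\chi$, and $1$ everywhere else. Then $h-\chi P$ is supported on $X$. Since $2\kappa+d<n$, we have $\Pi\chi P\Pi=0$, and therefore
$$
\Pi h\Pi=\Pi(h-\chi P)\Pi.
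$$
The right hand side factors through restriction from $\mathcal V$ to $X$, so its rank is at most $\dim\mathcal V|_X$. The left hand side is Hermitian with norm at most $1$, so its trace is at most its rank. In the basis of Walsh characters of $\mathcal V$, each diagonal entry of $\Pi h\Pi$ equals $\E[h]=\alpha-\beta+\xi$. Equations \eqref{dimEqn} and \eqref{isoEqn} now give
$$
(1-\theta)(\alpha-\beta+\xi)\leq\xi,\qquad\textrm{that is,}\qquad\alpha-\beta\leq\frac\theta{1-\theta}\,\xi.
$$
As $\theta<1/2$ and $\xi>0$, we conclude that $\alpha<\beta+\xi=1-\alpha$.
\end{proof}

\section{Concluding Remarks}

Our argument measures rank over a single field, and this is why Corollary \ref{sumCor} needs $m$ to be a prime power. When $m$ has two distinct prime factors we do not improve on Bourgain's bound, and the case of polylogarithmic degree is left open. Similarly, Corollary \ref{circuitCor} limits the total weight of the top threshold gate, and does not rule out polynomially many inputs with arbitrary real weights.

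We have made no effort to optimize the factor $256q^{11}$ in Theorem \ref{mainThm}. For parity, when $d+1$ is a power of the odd characteristic, the symmetric examples of Section \ref{sumSec} give Boolean polynomials of degree $d$ whose correlation decays like $\cos(\pi/(2d+2))^n$. It would be interesting to know whether this is the exact rate.

\end{document}
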